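\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Global shadowing and algebraicity of Smale spaces]{Global shadowing and algebraicity of Smale spaces\\ with connected unstable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37D20; 37B65, 20F65}
\keywords{Smale spaces, hyperbolic attractors, global shadowing, infra-nilmanifolds, solenoids, Putnam homology}

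\begin{document}

\begin{abstract}
We classify the Smale spaces with connected unstable sets which have a covering space where every pseudo-orbit with bounded jumps is shadowed by a unique orbit.
They are exactly the natural extensions of hyperbolic affine endomorphisms of infra-nilmanifolds.

Nothing is assumed about the stable sets, the rates of expansion, or the deck group, which need not be finitely generated.
The result therefore applies to hyperbolic attractors as well as to Anosov diffeomorphisms.
As an application we express Putnam's homology of these systems through Lie algebra cohomology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Smale spaces were introduced by D.~Ruelle~\cite{ruelle} as a topological model for the basic sets of Axiom~A diffeomorphisms.
With their classification in view, I.~F.~Putnam attached homology groups to them~\cite{putnam}.
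V.~Proietti and M.~Yamashita identified these groups with groupoid homology for all non-wandering Smale spaces, and with the twisted cohomology of the space itself when the unstable sets are Euclidean~\cite{py}.
Here we turn to the classification problem, for Smale spaces whose unstable sets are connected.
This class contains all Anosov diffeomorphisms and all hyperbolic attractors.

Its algebraic members are the natural extensions of hyperbolic affine endomorphisms of infra-nilmanifolds, and much work has gone into recognizing them.
M.~Shub and M.~Gromov proved that expanding maps of closed manifolds are algebraic~\cite{shub,gromov}.
J.~Franks and A.~Manning proved the same for Anosov diffeomorphisms of infra-nilmanifolds~\cite{franks,manning}; see~\cite{sumi} for noninvertible maps.
On an arbitrary closed manifold, an Anosov diffeomorphism is known to be algebraic when its spectrum is pinched~\cite{brinmanning}, or when its foliations form a global product with polynomial bounds~\cite{hammerlindl}.
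The closest result for Smale spaces is due to V.~Nekrashevych~\cite{nek}: a connected and locally connected Smale space is algebraic if its local product structure becomes global on a covering space with virtually nilpotent deck group.
In these theorems nilpotency is either assumed, or deduced from Gromov's theorem through a hypothesis that directly bounds growth.

The algebraic examples have a qualitative property, implicit in~\cite{franks}: on a suitable covering space the shadowing lemma holds for pseudo-orbits whose jumps are merely bounded.
We call such a space a \emph{shadowing cover} (Definition~\ref{def:triple}); for related notions see~\cite{handel,ishiismillie}.
Our main result is that this property characterizes them.

\begin{theoremA}[Theorem~\ref{thm:main}]\label{thmA}
Let $(X,\phi)$ be a Smale space with connected unstable sets.
Then $(X,\phi)$ has a shadowing cover if and only if it is topologically conjugate to the natural extension of a hyperbolic affine endomorphism of an infra-nilmanifold.
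\end{theoremA}

The stable sets are arbitrary, and the deck group is an arbitrary countable group.
Their structure is part of the conclusion.
In the smooth setting we obtain the following.

\begin{theoremA}[Corollary~\ref{cor:smooth}]\label{thmB}
A hyperbolic attractor with a shadowing cover is homeomorphic to an infra-nilmanifold or to a Cantor set bundle over one.
An Anosov diffeomorphism of a closed connected manifold is topologically conjugate to a hyperbolic affine diffeomorphism of an infra-nilmanifold if and only if its universal cover is a shadowing cover.
\end{theoremA}

We have no a priori bound on the growth of the deck group $\Gamma$, and we do not use the polynomial growth theorem.
Instead we study the action of $\Gamma$ on the space $A$ of stable leaves of the cover.
Every unstable leaf induces a metric on $A$.
These metrics need not be uniformly comparable, even for automorphisms of nilmanifolds.
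The key step is that the largest pseudometric lying below all of them is nonzero.
A branching argument shows that the resulting metric quotient of $A$ is locally compact, and, as in~\cite{gromov}, the Montgomery--Zippin theorem makes its isometry group a Lie group.
This gives a toral or solenoidal factor of a finite cover of $X$.
A second application of the branching argument shows that a fiber of this factor again has connected unstable sets, so the construction can be repeated.
It stops because each step uses a definite amount of entropy.

Together with the duality theorem of~\cite{py}, Theorem~\ref{thmA} determines the homology.

\begin{theoremA}[Theorem~\ref{thm:homology}]\label{thmC}
Let $(X,\phi)$ have connected unstable sets and a shadowing cover.
Let $\fn$ and $P$ be the Lie algebra and the holonomy group of its algebraic model, and let $\fn^u\subset\fn$ be the unstable subspace, of dimension $u$.
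Then
\[
H^s_k(X,\phi)\otimes\R\cong\bigl(H^{u-k}(\fn)\otimes\textstyle\bigwedge^u\fn^u\bigr)^P .
\]
\end{theoremA}

Let us state what is not proved.
We do not show that every Anosov diffeomorphism has a shadowing cover.
By Theorem~\ref{thmA} this is equivalent to the conjecture that they are all algebraic, which we leave open.
Nor do we classify shadowing covers when neither the stable nor the unstable sets are connected.
Further examples occur there, such as full shifts and the solenoid dual to multiplication by $3/2$ on $\Z[1/6]$.

\medskip
Section~\ref{sec:prelim} introduces shadowing covers and the algebraic examples.
Section~\ref{sec:metrics} contains the main geometric arguments, on invariant pseudometrics.
In Section~\ref{sec:abelian} we use them to construct abelian quotients and to control their fibers.
Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:class}, and Theorem~\ref{thmC} in Section~\ref{sec:homology}.

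\section{Preliminaries}\label{sec:prelim}

\subsection{Smale spaces}

We use the definition in~\cite{putnam}, and need only the following facts about a Smale space $(X,\phi)$ with metric $d$.
Put
\[
X^u(x,\epsilon)=\{y\in X\mid d(\phi^{-n}x,\phi^{-n}y)\le\epsilon\text{ for all }n\ge0\}.
\]
There are $\epsilon_X>0$ and $\lambda_X>1$ such that
\begin{equation}\label{eq:smale}
d(\phi^{-1}x,\phi^{-1}y)\le\lambda_X^{-1}d(x,y)\qquad(y\in X^u(x,\epsilon_X)).
\end{equation}
The \emph{unstable set} $X^u(x)$ consists of the points backward asymptotic to $x$.
It carries the topology in which the sets $X^u(y,\epsilon)$, for small $\epsilon$, form a neighborhood basis at $y$, and connectedness refers to this topology.
Since $\phi$ is expansive, its topological entropy $h(\phi)$ is finite.

\subsection{Shadowing covers}

Let $Y$ be a nonempty second countable locally compact Hausdorff space, on which a countable group $\Gamma$ acts freely, properly and cocompactly.
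We fix a compact set $Q$ with $\Gamma Q=Y$.
Let $F$ be a homeomorphism of $Y$ normalizing $\Gamma$, and write $\alpha(\gamma)=F\gamma F^{-1}$.
Both $\Gamma$ and $F$ act diagonally on $Y\times Y$, and \emph{invariant} will mean $\Gamma$-invariant.

A subset of $Y\times Y$ is \emph{bounded} if it is contained in the $\Gamma$-orbit of a compact set.
By properness, if $(x,y)$ ranges over a bounded set and $x$ over a compact set, then $y$ stays in a compact set.
Bounded sets are preserved by finite unions, by inversion and composition of relations, and by $F^{\pm1}$.

A sequence $(y_n)_{n\in\Z}$ is a \emph{$C$-pseudo-orbit} if $(Fy_n,y_{n+1})\in C$ for all $n$.
It is \emph{$D$-shadowed} by $y$ if $(y_n,F^ny)\in D$ for all $n$.
We omit $C$ or $D$ when the condition holds for some bounded set.

\begin{definition}\label{def:triple}
We call $(Y,\Gamma,F)$ a \emph{shadowing triple} if every pseudo-orbit is shadowed by exactly one point.
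It is a \emph{shadowing cover} of $(X,\phi)$ if, in addition, the homeomorphism of $\Gamma\backslash Y$ induced by $F$ is conjugate to $\phi$.
\end{definition}

The space $Y$ is not assumed to be connected.
Replacing $\Gamma$ by an $\alpha$-invariant subgroup of finite index gives another shadowing triple.
In the rest of the paper $(Y,\Gamma,F)$ denotes a shadowing triple.

\begin{lemma}\label{lem:uniform}
Let $C$ be a bounded set.
\begin{enumerate}
\item There is a bounded set $D$ such that every $C$-pseudo-orbit is $D$-shadowed.
\item For every invariant open neighborhood $U$ of the diagonal there is $m$ such that, if $(F^nx,F^ny)\in C$ for $|n|\le m$, then $(x,y)\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $C$ is closed and invariant, and contains $Q\times Q$.

(1) Let $(D_k)$ be a cofinal increasing sequence of closed invariant bounded sets.
If the claim fails, then for each $k$ some $C$-pseudo-orbit is not $D_k$-shadowed.
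By compactness the same holds for a finite segment of it, say $(y_n)_{0\le n\le l}$ after reindexing.
For $\gamma\in\Gamma$ the segment $(\alpha^n(\gamma)y_n)$ has the same two properties.
Given any $y$, we can choose $\gamma$ with $(Fy,\gamma y_0)\in C$.
So we can concatenate such segments for all $k$, and continue backwards by an orbit.
The resulting $C$-pseudo-orbit is not shadowed, a contradiction.

(2) Otherwise there are counterexamples $(x_m,y_m)$ for all $m$, and we may take $x_m\in Q$.
A limit point is a pair of distinct points shadowing the same orbit.
\end{proof}

Write $x\sim_sy$ if $\{(F^nx,F^ny)\mid n\ge0\}$ is bounded, and define $x\sim_uy$ in the same way with $n\le0$.
For $x,y\in Y$ there is a unique point $[x,y]$ with $[x,y]\sim_sx$ and $[x,y]\sim_uy$.
It is the shadow of the pseudo-orbit equal to $F^ny$ for $n<0$ and to $F^nx$ for $n\ge0$.

\begin{lemma}\label{lem:product}\leavevmode
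\begin{enumerate}
\item The map $(x,y)\mapsto[x,y]$ is continuous.
\item If $C$ is a bounded set of $\sim_u$-equivalent pairs and $U$ is an invariant open neighborhood of the diagonal, then $F^{-n}C\subset U$ for all large $n$. The same holds for $\sim_s$ and $F^n$.
\item For all $\gamma\in\Gamma$ and $m\ge1$, the map $\gamma F^m$ has exactly one fixed point.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(x_k,y_k)\to(x,y)$.
By Lemma~\ref{lem:uniform}(1), the points $[x_k,y_k]$ $D$-shadow their pseudo-orbits for a single closed bounded set $D$.
They therefore stay in a compact set, and every limit point shadows the pseudo-orbit defining $[x,y]$.

(2) If $x\sim_uy$ then $y=[y,x]$.
By Lemma~\ref{lem:uniform}(1) the set $\bigcup_{n\ge0}F^{-n}C$ is bounded, and Lemma~\ref{lem:uniform}(2) applies to it.

(3) If $y$ shadows a constant sequence, so does $Fy$.
Hence $F$ has a fixed point, which is unique.
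It remains to see that $(Y,\Gamma,\gamma F^m)$ is a shadowing triple.
For $\gamma=1$, interpolate a pseudo-orbit of $F^m$ by orbit segments of $F$.
In general put $\gamma_k=(\gamma F^m)^kF^{-mk}\in\Gamma$.
The bijection $(y_k)\mapsto(\gamma_ky_k)$ takes orbits and pseudo-orbits of $F^m$ to those of $\gamma F^m$, and respects shadowing.
\end{proof}

Let $o$ be the fixed point of $F$, and assume $o\in Q$.
Let $A$ be the $\sim_u$-class of $o$ and $B$ its $\sim_s$-class.
By Lemma~\ref{lem:product}(1) these sets are closed, and $(a,b)\mapsto[a,b]$ is a homeomorphism $A\times B\to Y$.
We identify $Y$ with $A\times B$ and write $o=(a_0,b_0)$.
Since $\Gamma$ and $F$ preserve both relations, they act on $A$ and on $B$, and their action on $Y$ is diagonal.

The actions of $\Gamma$ on $A$ and on $B$ are free.
Indeed, the pairs $(y,\gamma y)$ with $\gamma\ne1$ form a closed set which misses the diagonal and is preserved by $\Gamma$ and $F$.
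By Lemma~\ref{lem:product}(2) no such pair is $\sim_s$- or $\sim_u$-equivalent.

\subsection{Factors and fibers}

Call a sequence $(\gamma_n)_{n\in\Z}$ in $\Gamma$ \emph{admissible} if its \emph{jumps} $\alpha(\gamma_n)^{-1}\gamma_{n+1}$ take finitely many values, or equivalently if $(\gamma_no)$ is a pseudo-orbit.
A \emph{code} of $y\in Y$ is a sequence with $F^ny\in\gamma_nQ$.
Its jumps lie in the finite set
\[
S_0=\{s\in\Gamma\mid FQ\cap sQ\neq\emptyset\}.
\]
Shadowing says that for every admissible $(\gamma_n)$ there is a unique $y$ whose codes $(\gamma'_n)$ make $\{\gamma_n^{-1}\gamma'_n\}$ finite.

\begin{proposition}\label{prop:factor}
Let $(Y',\Gamma',F')$ be another shadowing triple, and let $q\colon\Gamma\to\Gamma'$ be a surjective homomorphism with $q\alpha=\alpha'q$ and kernel $K$.
\begin{enumerate}
\item There is a continuous $q$-equivariant surjection $\pi\colon Y\to Y'$ with $\pi F=F'\pi$. It is a homeomorphism if $K$ is trivial.
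\item The triple $(\pi^{-1}(o'),K,F)$ is a shadowing triple. Its two factors are $A\cap\pi^{-1}(o')$ and $B\cap\pi^{-1}(o')$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $(\gamma_n)$ is a code of $y$, let $\pi(y)$ be the shadow of $(q(\gamma_n)o')$.
By uniqueness of shadows, $\pi$ is well defined, is equivariant and intertwines $F$ with $F'$.
If $y_k\to y$, then codes of a subsequence converge termwise to a code of $y$, and continuity follows as in Lemma~\ref{lem:product}(1).
A code of $y'\in Y'$ lifts to an admissible sequence in $\Gamma$: lift its initial term and its finitely many jumps.
The corresponding point of $Y$ maps to $y'$.
If $q$ is bijective, the same construction for $q^{-1}$ gives the inverse of $\pi$.

(2) If $\gamma Q$ meets $\pi^{-1}(o')$, then $o'\in q(\gamma)\pi(Q)$, which leaves finitely many possibilities for $q(\gamma)$.
So $K$ acts cocompactly on the closed set $\pi^{-1}(o')$.
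It follows that a set of pairs in this fiber is bounded for $K$ if and only if it is bounded for $\Gamma$.
If $y$ shadows a pseudo-orbit in the fiber, then $\pi(y)$ shadows the constant sequence $o'$, so $\pi(y)=o'$.
The relations $\sim_s$ and $\sim_u$ of the fiber are the restrictions of those of $Y$, which gives the last claim.
\end{proof}

\subsection{The algebraic examples}\label{sec:examples}

Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\fn$.
An \emph{infra-nilmanifold} is a quotient $M=\Delta_0\backslash N$, where $\Delta_0$ is a torsion-free discrete cocompact subgroup of $N\rtimes P$ for a finite group $P\subset\Aut(N)$.
We take $P$ to be the group of linear parts of $\Delta_0$, called the \emph{holonomy group}.
An element $\Phi\in N\rtimes\Aut(N)$ with $\Phi\Delta_0\Phi^{-1}\subset\Delta_0$ induces a finite covering $g\colon M\to M$, called an \emph{affine endomorphism}.
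It is \emph{hyperbolic} if the linear part $\beta$ of $\Phi$ has no eigenvalue of modulus one on $\fn$.
Its \emph{natural extension} is the shift on $\varprojlim(M,g)$.

We use two classical facts~\cite{dekimpe,leeraymond}.
Every finitely generated torsion-free virtually nilpotent group is isomorphic to such a group $\Delta_0$.
Every injective endomorphism of $\Delta_0$ is conjugation by such a map $\Phi$; the eigenvalues of $\beta$ are then those of the induced automorphism of the Malcev Lie algebra.

\begin{proposition}\label{prop:model}
The natural extension of a hyperbolic affine endomorphism has a shadowing cover with group $\Delta=\bigcup_n\Phi^{-n}\Delta_0\Phi^n$, on which $\alpha$ is conjugation by $\Phi$.
Its factor $A$ is homeomorphic to the unstable subspace $\fn^u$ of $\beta$.
\end{proposition}

\begin{proof}
Put $\Delta_n=\alpha^n(\Delta_0)$ for $n\in\Z$, and $Z=\varprojlim\Delta/\Delta_n$.
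Give distinct points of $Z$ the distance $2^{-n}$, where $n$ is maximal such that they agree in $\Delta/\Delta_n$.
This is a proper $\Delta$-invariant metric, and $\alpha$ induces a bijection of $Z$ which halves distances.
The groups of linear parts of the $\Delta_n$ are finite, conjugate and nested, so they all equal $P$.
Hence $\Delta$ preserves a left-invariant Riemannian metric on $N$.

Let $Y=N\times Z$ and $F=\Phi\times\alpha$.
The translates of $N\times\varprojlim\Delta_0/\Delta_n$ partition $Y$ into open sets, and this set has stabilizer $\Delta_0$.
So the action of $\Delta$ is free, proper and cocompact, with quotient $\varprojlim\Delta_n\backslash N$.
The maps $\Phi^{-n}$ identify this quotient with $\varprojlim(M,g)$, and $F$ with the shift.
Bounded sets are those of bounded distance, so shadowing can be checked in each factor.

A pseudo-orbit $(\xi_n)$ in $Z$ has the unique shadow $\lim_k\alpha^k(\xi_{-k})$.
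A pseudo-orbit in $N$ satisfies $\Phi(x_n)=x_{n+1}c_n$ with $(c_n)$ bounded, and $(x_nw_n)$ is an orbit if and only if $w_{n+1}=c_n\beta(w_n)$.
If $N$ is abelian, this equation has a unique bounded solution by hyperbolicity.
In general, solve it modulo the center by induction, and choose a bounded lift of the solution.
The central correction then satisfies an equation of the abelian kind.
Finally, if $x_0\in N$ is the fixed point of $\Phi$, then $A$ is the product of $x_0\exp(\fn^u)$ with a point of $Z$.
\end{proof}

When $M$ is a torus and $\Phi$ is linear, $\Delta$ acts on $A=\fn^u$ by translations, through the projection along the stable subspace.

\section{Invariant pseudometrics}\label{sec:metrics}

\subsection{Metrics on the unstable leaves}

\begin{definition}
A \emph{scale} of ratio $\kappa>1$ on $(Y,\Gamma,F)$ is a continuous function $(a,a',b)\mapsto d_b(a,a')$ on $A\times A\times B$, such that each $d_b$ is a metric and
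\[
d_{\gamma b}(\gamma a,\gamma a')=d_b(a,a')\quad(\gamma\in\Gamma),\qquad d_{Fb}(Fa,Fa')=\kappa\,d_b(a,a').
\]
\end{definition}

A scale passes, with the same ratio, to $\alpha$-invariant subgroups of finite index and to the fibers in Proposition~\ref{prop:factor}.

\begin{lemma}\label{lem:scale}
A shadowing cover of a Smale space has a scale, and $A$ is homeomorphic to each unstable set.
\end{lemma}

\begin{proof}
Lift and truncate the metric of $X$.
This gives a bounded invariant metric $\tilde d$ on $Y$ such that the projection maps balls of a fixed small radius isometrically onto balls.
For $1<\kappa<\lambda_X$ put
\[
d_b(a,a')=\sum_{n\in\Z}\kappa^{-n}\,\tilde d\bigl(F^n(a,b),F^n(a',b)\bigr).
\]
By Lemma~\ref{lem:product}(2) and~\eqref{eq:smale}, the series converges uniformly on compact sets.
It defines a scale.

Let $x\in X$ be the image of $\tilde x=(a,b)$.
Since $F^{-1}$ is uniformly continuous, for small $\epsilon$ the set $X^u(x,\epsilon)$ is the image of
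\[
\{y\in Y\mid\tilde d(F^{-n}\tilde x,F^{-n}y)\le\epsilon\text{ for all }n\ge0\}.
\]
By Lemma~\ref{lem:product}(2) these sets form a neighborhood basis of $\tilde x$ in $A\times\{b\}$.
Applying this along backward orbits, we see that $A\times\{b\}$ projects onto $X^u(x)$ by a local homeomorphism.
The projection is injective because $\Gamma$ acts freely on $B$.
\end{proof}

In the rest of this section and in Section~\ref{sec:abelian} we fix a scale of ratio $\kappa$.
We write $A_b(a,r)$ for the closed ball in the metric $d_b$.

We regard $d$ as a function on the set of $\sim_u$-equivalent pairs.
Its sublevel sets are bounded.
To see this, let $U$ be a bounded invariant open neighborhood of the diagonal.
On the equivalent pairs in $FU\setminus U$ the function $d$ has a positive lower bound $c$, by cocompactness.
By Lemma~\ref{lem:product}(2), every equivalent pair outside $U$ is mapped into $FU\setminus U$ by some $F^{-n}$ with $n\ge0$.
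So $\{d<c\}\subset U$, and $\{d<c\kappa^n\}\subset F^nU$.
In particular each $d_b$ is a proper metric which induces the topology of $A$.

\begin{definition}
A pseudometric $\sigma$ on $A$ is \emph{self-similar} of ratio $\lambda>1$ if it is continuous and $\Gamma$-invariant, and $\sigma(Fa,Fa')=\lambda\sigma(a,a')$.
We write $A_\sigma$ for the metric space obtained by identifying points at distance zero.
\end{definition}

\begin{lemma}\label{lem:recurrence}\leavevmode
\begin{enumerate}
\item There is $L$ such that every ball $A_b(a,\kappa^n)$, $n\in\Z$, is covered by $L$ balls for $d_b$ of radius $\kappa^{n-1}$.
\item Every $\Gamma$-orbit in $A$ is dense.
\item Let $\sigma$ be self-similar and $W\subset A$ finite. There is $R$ such that for every $(a,b)\in Y$ some $\gamma\in\Gamma$ satisfies $\sigma(\gamma a_0,a)<1$ and $\gamma W\subset A_b(a,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
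(1) We may assume $n=0$ and $(a,b)\in Q$.
These balls lie in one compact set, and the claim follows from continuity of the scale.

(2) Every orbit meets the projection of $Q$ to $A$.
This projection lies in $A_b(a,r)$ for a fixed $r$ and all $(a,b)\in Q$.
By invariance every orbit meets every ball of radius $r$.
As $F$ permutes the orbits, the same holds with radius $r\kappa^{-n}$.

(3) By (2) and compactness, finitely many $\gamma$ suffice to achieve $\sigma(\gamma a_0,a)<1$ for all $(a,b)\in Q$.
Choose $R$ large enough for these, and use invariance.
\end{proof}

\subsection{Existence}

Define
\[
\rho(a,a')=\inf\sum_{i=1}^kd_{e_i}(x_{i-1},x_i),
\]
where the infimum is over all finite sequences $a=x_0,\dots,x_k=a'$ in $A$ and all $e_1,\dots,e_k\in B$.
It is continuous because $\rho\le d_{b_0}$, and so it is a self-similar pseudometric of ratio $\kappa$.

\begin{proposition}\label{prop:nonzero}
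If $A$ has more than one point, then $\rho$ is not identically zero.
\end{proposition}

\begin{proof}
Suppose that $\rho=0$.
Call a triple $\ell=(a,a',b)$ with $a\ne a'$ a \emph{link}.
Its length is $|\ell|=d_b(a,a')$, its base point is $(a,b)\in Y$, and its level is the integer $n$ with $\kappa^{-n-1}<|\ell|\le\kappa^{-n}$.

The endpoints of a link with $\kappa^{-1}\le|\ell|\le1$ are joined by a chain of links of total length less than $1/(2\kappa^2)$.
The same chain serves all nearby links, after moving its first and last point.
The links in this range of lengths form a compact set modulo $\Gamma$, so finitely many chains suffice.
Using $\Gamma$ and $F$, we obtain a bounded set $C$, containing the diagonal, with the following property.
Every link $\ell$, of level $n$ and with base point $y$, can be replaced by a chain of links with the same endpoints, called its \emph{children}, such that:
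\begin{itemize}
\item their total length is at most $|\ell|/(2\kappa)$, and so their levels exceed $n$;
\item the base point $y'$ of every child satisfies $(F^ny,F^ny')\in C$.
\end{itemize}

Take $D$ for this $C$ as in Lemma~\ref{lem:uniform}(1).
The quadruples $(a,a',b,b')$ with $d_b(a,a')\le1$ and $((a,b),(a,b'))\in D$ form a relatively compact set modulo $\Gamma$.
Let $c$ be an upper bound for $d_{b'}(a,a')$ on this set.

Fix a link $\ell^0$, and let $\ell^0,\ell^1,\dots,\ell^k$ be a sequence of links, each a child of the previous one.
Denote their levels by $n_0<\dots<n_k$ and their base points by $y^j=(a^j,b^j)$.
Consider the sequence which follows the orbit of $y^0$ before time $n_0$, and passes from the orbit of $y^j$ to that of $y^{j+1}$ at time $n_j$, for $0\le j<k$.
It is a $C$-pseudo-orbit.
Its shadow has the future of $y^k$ and the past of $y^0$, so it is the point $(a^k,b^0)$.
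At time $n_k$ we get
\[
\bigl(F^{n_k}(a^k,b^k),F^{n_k}(a^k,b^0)\bigr)\in D.
\]
Since $F^{n_k}\ell^k$ has length at most one, the endpoints of $\ell^k$ are at $d_{b^0}$-distance at most $c\kappa^{-n_k}\le c\kappa|\ell^k|$.

The descendants of $\ell^0$ in generation $k$ form a chain between its endpoints, of total length at most $2^{-k}|\ell^0|$.
The triangle inequality for $d_{b^0}$ gives $|\ell^0|\le c\kappa2^{-k}|\ell^0|$ for all $k$, which is absurd.
\end{proof}

\subsection{Local compactness}

Balls for a self-similar pseudometric may be unbounded in $A$, so it is not evident that $A_\sigma$ is locally compact.
We show that a large separated set in such a ball could be reproduced at every place and at every scale, which contradicts Lemma~\ref{lem:recurrence}(1).

\begin{proposition}\label{prop:open}
Let $\sigma$ be self-similar of ratio $\lambda$.
There is $R$ such that, whenever $b\in B$, $n\in\Z$ and $\sigma(a,a')\le\lambda^{-n}$, the ball $A_b(a,R\kappa^{-n})$ contains a point $a''$ with $\sigma(a'',a')=0$.
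The map $A\to A_\sigma$ is open, and $A_\sigma$ is a proper metric space of finite topological dimension.
\end{proposition}

\begin{proof}
By cocompactness and scaling there is $c$ such that
\begin{equation}\label{eq:modulus}
d_b(a,a')\le\kappa^{-n}\quad\Longrightarrow\quad\sigma(a,a')\le c\lambda^{-n}.
\end{equation}
We first show that the $\sigma$-ball of radius $2$ around $a_0$ is totally bounded.
Given $\epsilon>0$, choose $m\ge1$ with $6\sum_{j\ge1}\lambda^{-mj}\le\epsilon/2$.
Suppose that the ball contains $\nu$ points at mutual $\sigma$-distance at least $\epsilon$.
By Lemma~\ref{lem:recurrence}(3) and scaling, there is $r$ with the following property.
Every ball $A_b(a,r\kappa^{-mj})$ contains $\nu$ points which are within $\sigma$-distance $3\lambda^{-mj}$ of $a$, and at mutual $\sigma$-distance at least $\epsilon\lambda^{-mj}$.

Keep $b=b_0$ fixed, start from $a_0$, and replace each point by $\nu$ such points, successively for $j=0,\dots,k-1$.
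We obtain $\nu^k$ points in $A_{b_0}(a_0,r/(1-\kappa^{-m}))$.
Two of them which separate at stage $j$ are at $\sigma$-distance at least
\[
\epsilon\lambda^{-mj}-6\sum_{i>j}\lambda^{-mi}\ge\frac\epsilon2\lambda^{-mk}.
\]
Fix $l$ with $2c\lambda^{-l}<\epsilon/2$.
By~\eqref{eq:modulus}, a ball for $d_{b_0}$ of radius $\kappa^{-mk-l}$ contains at most one of these points.
Lemma~\ref{lem:recurrence}(1) now gives $\nu^k\le c'L^{mk}$, with $c'$ independent of $k$.
Hence $\nu\le L^m$, and total boundedness follows.

Let $W$ be a finite $\lambda^{-1}$-net for this $\sigma$-ball, and take $R_0$ for $W$ as in Lemma~\ref{lem:recurrence}(3).
If $\sigma(a,a')\le1$, then for every $b$ the ball $A_b(a,R_0)$ contains a point within $\sigma$-distance $\lambda^{-1}$ of $a'$.
Iterating with scaling, we get $x_0=a,x_1,x_2,\dots$ with
\[
d_b(x_j,x_{j+1})\le R_0\kappa^{-j},\qquad\sigma(x_j,a')\le\lambda^{-j}.
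\]
Their limit is the required point $a''$ for $n=0$, with $R=R_0/(1-\kappa^{-1})$.
Other values of $n$ follow by scaling.

Thus $A\to A_\sigma$ is open, and every closed ball of $A_\sigma$ lies in the image of a compact set.
Moreover every ball of radius $\lambda^n$ in $A_\sigma$ is covered by $|W|$ balls of radius $\lambda^{n-1}$.
So the Hausdorff dimension of $A_\sigma$ is finite, and with it the topological dimension.
\end{proof}

\section{Abelian quotients}\label{sec:abelian}

\subsection{Connectedness}

So far we have not used that $A$ is connected.
The first conclusion of the next lemma parallels a result of~\cite{nek} on the leaves of Smale spaces.

\begin{lemma}\label{lem:connected}
Suppose that for every $b\in B$ any two points of $A$ are joined by a finite chain with steps of $d_b$-length less than $1$. This holds in particular if $A$ is connected.
\begin{enumerate}
\item There is $c$ such that any $a,a'\in A$ are joined, for every $b$, by a path of $d_b$-diameter at most $c\,d_b(a,a')$. So $A$ is connected and locally connected.
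\item There is a finitely generated subgroup $\Gamma_0$ with $\alpha(\Gamma_0)\subset\Gamma_0$ and $\Gamma=\bigcup_n\alpha^{-n}(\Gamma_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By scaling, chains with steps less than $\kappa^{-1}$ also exist.
By compactness there is $m\ge2$ such that points with $d_b(a,a')\le1$ are joined by such a chain with exactly $m$ steps, repetitions being allowed.
Subdivide each step in the same way at the next scale, and continue.
This defines a H\"older map from the $m$-adic rationals in $[0,1]$ to the complete space $(A,d_b)$.
It extends to a path of diameter at most $2m/(\kappa-1)$.
Now rescale.

(2) Let $E$ be a bounded invariant set which contains an invariant open neighborhood of the diagonal and all $\sim_u$-equivalent pairs with $d\le1$.
The set
\[
S=\{s\in\Gamma\mid(Q\times sQ)\cap E\ne\emptyset\}
\]
is finite.
Following a chain from $o$, we see that $\gamma\in\langle S\rangle$ whenever $\gamma Q$ meets $A\times\{b_0\}$.
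For any $\gamma\in\Gamma$, the points $F^n(\gamma a_0,b_0)\in A\times\{b_0\}$ and $F^n(\gamma o)=\alpha^n(\gamma)o$ form a pair in $E$ for large $n$, by Lemma~\ref{lem:product}(2).
So $\alpha^n(\gamma)\in\langle S\rangle$ for large $n$.
Choose $m\ge1$ with $\alpha^m(S)\subset\langle S\rangle$, and let $\Gamma_0$ be generated by $S,\alpha(S),\dots,\alpha^{m-1}(S)$.
\end{proof}

In this situation $\Gamma$ is an increasing union of groups with a bounded number of generators.
Hence $H_1(\Gamma,\Q)$ has finite dimension, and $\Gamma$ has finitely many homomorphisms to each finite group.
In particular every subgroup of finite index contains a characteristic subgroup of finite index.

\subsection{Linear representations}

The following is Burnside's trace argument, applied to twisted conjugacy classes; similar arguments are familiar in the theory of Reidemeister numbers.

\begin{lemma}\label{lem:unipotent}
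Let $r$ be a finite-dimensional complex representation of $\Gamma$ with $r\circ\alpha\cong r$.
Then a subgroup of finite index acts by unipotent matrices.
\end{lemma}

\begin{proof}
The automorphism $\alpha$ permutes the isomorphism classes of the composition factors of $r$.
It is therefore enough to show that $r$ has finite image if it is irreducible and $r(\alpha^m\gamma)=Tr(\gamma)T^{-1}$ for some $m\ge1$ and some $T$.

Put $\chi(\gamma)=\tr(r(\gamma)T)$, so that $\chi(\delta^{-1}\gamma\alpha^m(\delta))=\chi(\gamma)$.
By Lemma~\ref{lem:product}(3), the map $\gamma F^m$ fixes a point of $\delta Q$ for some $\delta$.
Then $\delta^{-1}\gamma\alpha^m(\delta)$ lies in the finite set $\{s\mid sF^mQ\cap Q\ne\emptyset\}$.
So $\chi$ takes finitely many values.
By Burnside's theorem there are $\delta_1,\dots,\delta_k$ such that the matrices $r(\delta_i)T$ form a basis of the full matrix algebra.
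Then $r(\gamma)$ is determined by the numbers $\chi(\gamma\delta_i)$.
\end{proof}

\begin{lemma}\label{lem:hyperbolic}
There is no nonzero homomorphism $t\colon\Gamma\to\C$ with $t\circ\alpha=\zeta t$ and $|\zeta|=1$.
\end{lemma}

\begin{proof}
Suppose that there is one, and put $c=\max_{s\in S_0}|t(s)|$.
Along a code, $|t(\gamma_n)|$ increases by at most $c$ at each step.
By shadowing, every admissible sequence satisfies $\limsup_{n\to\infty}|t(\gamma_n)|/n\le c$.

The real span $E$ of $t(\Gamma)$ is nonzero and $\zeta E=E$.
Choose a finite set $S\subset\Gamma$ such that the convex hull of $t(S)$ contains the ball of radius $c+1$ around $0$ in $E$.
For each $v\in E$ some $s\in S$ has $|v+t(s)|\ge|v|+c+1$.
So there is an admissible sequence with $|t(\gamma_n)|\ge(c+1)n$ for $n\ge0$, a contradiction.
\end{proof}

\subsection{Lie structure}

We use the Montgomery--Zippin theorem~\cite[Section~6.3]{mz} in the same form as~\cite{gromov}: if a proper metric space is connected, locally connected and of finite topological dimension, and its isometry group acts transitively, then that group is a Lie group.

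\begin{proposition}\label{prop:lie}
Let $A$ be connected and let $\sigma$ be self-similar of ratio $\lambda$.
Then $A_\sigma$ can be identified with a simply connected nilpotent Lie group $N$, with $a_0$ as the identity, so that:
\begin{enumerate}
\item a characteristic subgroup $\Gamma'$ of finite index in $\Gamma$ acts through a dense group of left translations;
\item $F$ acts by an automorphism all of whose eigenvalues have modulus at least $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:open} and Lemma~\ref{lem:connected}(1), the space $A_\sigma$ is proper, connected, locally connected and of finite dimension.
Let $H$ be the closure of the image of $\Gamma$ in its isometry group.
It acts properly and has dense orbits, so it is transitive.
By the Montgomery--Zippin theorem $H$ is a Lie group.
Its identity component $N$ has open orbits, so it is transitive too.
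As stabilizers are compact, $H/N$ is finite.

The similarity $F$ of $A_\sigma$ normalizes $H$, and induces an automorphism $\beta$ of $N$.
So Lemma~\ref{lem:unipotent} applies to the adjoint representation of $\Gamma$ on the Lie algebra $\fn$.
Choose a characteristic subgroup $\Gamma'$ of finite index which maps into $N$ and acts unipotently on $\fn$.
The closure of its image has finite index in $N$, and hence equals $N$.
Thus $\Ad(N)$ is unipotent, and $N$ is nilpotent by Engel's theorem.

The stabilizer of $a_0$ in $N$ is compact and acts unipotently on $\fn$, so it is central.
Since $N$ is transitive and acts faithfully, this stabilizer is trivial.
The orbit map of $a_0$ therefore identifies $N$ with $A_\sigma$, and $\beta$ with $F$.
A large power of $\beta^{-1}$ takes any loop into a contractible neighborhood of the identity, so $N$ is simply connected.

Finally, subdividing a one-parameter subgroup gives $\sigma(1,\exp v)\le c(1+|v|)$ for $v\in\fn$.
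Hence
\[
\lambda^n\sigma(1,\exp v)=\sigma(1,\exp\beta^nv)\le c(1+|\beta^nv|)
\]
for all $n\ge0$, which proves (2).
\end{proof}

\begin{corollary}\label{cor:eigenvalue}
If $A$ is connected and has more than one point, then there is a characteristic subgroup $\Gamma'$ of finite index such that $\alpha$ has an eigenvalue of modulus at least $\kappa$ on $H_1(\Gamma',\R)$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:lie} to $\rho$.
By Proposition~\ref{prop:nonzero} the group $N$ is nontrivial, and by density $H_1(\Gamma',\R)$ maps equivariantly onto the nonzero vector space $N/[N,N]$.
\end{proof}

\subsection{Connectedness of the fiber}

\begin{proposition}\label{prop:fiber}
Let $A$ be connected, and let $K$ be the kernel of $\Gamma\to H_1(\Gamma,\Q)$.
Then $\alpha$ is hyperbolic on $H_1(\Gamma,\R)$, and there is a closed set $Y_K\subset Y$ such that $(Y_K,K,F)$ is a shadowing triple with a scale of ratio $\kappa$ and with connected first factor $A_K$.
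\end{proposition}

\begin{proof}
Put $V=H_1(\Gamma,\R)$.
By Lemma~\ref{lem:connected}(2), the image of $\Gamma$ in $V$ is $\bigcup_n\alpha^{-n}\Lambda$ for a lattice $\Lambda$ with $\alpha\Lambda\subset\Lambda$.
By Lemma~\ref{lem:hyperbolic}, $\alpha$ is hyperbolic on $V$.
So $\Gamma/K$ is the group of the shadowing triple which Proposition~\ref{prop:model} attaches to the endomorphism $\alpha$ of the torus $V/\Lambda$.
Let $Y_K$ be the fiber given by Proposition~\ref{prop:factor}.
The factor map restricts to a continuous map $\pi\colon A\to V^u$ into the unstable subspace.
It satisfies $\pi F=\alpha\pi$, it intertwines the action of $\Gamma$ with translations, and $A_K=\pi^{-1}(0)$.
We must show that $A_K$ is connected.

Choose $\lambda>1$ smaller than the moduli of all eigenvalues on $V^u$.
The formula
\[
\delta(v,w)=\sum_{n\in\Z}\lambda^{-n}\min\bigl(1,|\alpha^n(v-w)|\bigr)
\]
defines a continuous translation-invariant metric on $V^u$, which $\alpha$ multiplies by $\lambda$.
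Let $\sigma(a,a')$ be the infimum of the $\delta$-diameters of $\pi(c)$, over all paths $c$ from $a$ to $a'$ in $A$.
This pseudometric is continuous by Lemma~\ref{lem:connected}(1), and so it is self-similar of ratio $\lambda$.
Moreover $\delta(\pi a,\pi a')\le\sigma(a,a')$.

Identify $A_\sigma$ with $N$ by Proposition~\ref{prop:lie}.
Then $\pi$ descends to a continuous map $N\to V^u$ which sends $1$ to $0$ and intertwines a dense group of left translations with translations.
It is therefore a homomorphism.
Its kernel is the exponential of a linear subspace, and in particular it is connected.

Take $R$ for $\sigma$ as in Proposition~\ref{prop:open}, and $n$ with $R\kappa^{-n}<1/3$.
Let $a,a'\in A_K$ and $b\in B$.
Since the kernel is connected, there are points $a=x_0,\dots,x_k=a'$ of $A_K$ with $\sigma(x_{i-1},x_i)<\lambda^{-n}$.
By the definition of $\sigma$, there is a path from $x_{i-1}$ to $x_i$ each of whose points $x$ satisfies $\sigma(x,x_i)<\lambda^{-n}$.
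By Proposition~\ref{prop:open}, each such $x$ is at $d_b$-distance less than $1/3$ from a point $x'$ with $\sigma(x',x_i)=0$, and then $x'\in A_K$.
Subdividing these paths finely, we get a chain from $a$ to $a'$ inside $A_K$ with steps of $d_b$-length less than $1$.
Lemma~\ref{lem:connected}(1), applied to $(Y_K,K,F)$, shows that $A_K$ is connected.
\end{proof}

\section{Classification}\label{sec:class}

\begin{theorem}\label{thm:main}
A Smale space $(X,\phi)$ with connected unstable sets has a shadowing cover if and only if it is conjugate to the natural extension of a hyperbolic affine endomorphism of an infra-nilmanifold.
Every shadowing cover is then isomorphic to one of those in Proposition~\ref{prop:model}.
\end{theorem}

\begin{proof}
One direction is Proposition~\ref{prop:model}.
For the other, let $(Y,\Gamma,F)$ be a shadowing cover.
By Lemma~\ref{lem:scale} it has a scale, of ratio $\kappa$ say, and $A$ is connected.
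Let $\Gamma_0$ be as in Lemma~\ref{lem:connected}(2).

\emph{Step 1: a series of characteristic subgroups.}
Put $Y_0=Y$ and $K_0=\Gamma$.
Suppose that $K_i$ is characteristic in $\Gamma$, and that $(Y_i,K_i,F)$ is a shadowing triple with a scale of ratio $\kappa$ and with connected first factor $A_i$.
If $A_i$ is a point we stop; then $K_i$ is trivial, because it acts freely on $A_i$.
Otherwise let $K_i'\subset K_i$ be given by Corollary~\ref{cor:eigenvalue}, and put
\[
V_i=H_1(K_i',\Q),\qquad K_{i+1}=\ker(K_i'\to V_i).
\]
Both $K_i'$ and $K_{i+1}$ are characteristic in $\Gamma$.
Proposition~\ref{prop:fiber}, applied to $(Y_i,K_i',F)$, provides $Y_{i+1}$.
On the finite-dimensional space $V_i$, the map $\alpha$ is hyperbolic and has an eigenvalue of modulus at least $\kappa$.

\emph{Step 2: each quotient $\Delta=\Gamma/K_i$ is virtually nilpotent.}
For $j<i$, the conjugation representation of $\Gamma$ on $V_j\otimes\C$ satisfies the hypothesis of Lemma~\ref{lem:unipotent}.
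So a subgroup of finite index in $\Delta$ acts unipotently on every $V_j$, and trivially on every finite group $K_j/K_j'$.
By Kolchin's theorem each $V_j$ has a flag on whose quotients this subgroup acts trivially.
As $K_j'/K_{j+1}$ embeds in $V_j$, the subgroup has a finite central series, and so it is nilpotent.

Let $\Delta_0$ be the image of $\Gamma_0$ in $\Delta$, a finitely generated virtually nilpotent group.
For suitable $m$, the subgroup $\Delta_0^m$ generated by the $m$-th powers is torsion-free, nilpotent and of finite index.
Hence
\[
\Delta^m=\bigcup_n\alpha^{-n}(\Delta_0^m)
\]
is an $\alpha$-invariant subgroup of $\Delta$, of index at most $[\Delta_0:\Delta_0^m]$.
It has the same Malcev Lie algebra as $\Delta_0^m$.
Our series induces a filtration of this algebra with quotients $V_0,\dots,V_{i-1}$.
So $\alpha$ induces a hyperbolic endomorphism $g_i$ of the nilmanifold with fundamental group $\Delta_0^m$, having at least $i$ eigenvalues of modulus at least $\kappa$.

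\emph{Step 3: the series terminates.}
Let $\Gamma''$ be the preimage of $\Delta^m$ in $\Gamma$.
By Propositions~\ref{prop:factor} and~\ref{prop:model}, the finite cover $\Gamma''\backslash Y$ of $X$ factors onto the natural extension of $g_i$.
Topological entropy is unchanged under finite covers and natural extensions, and does not increase under factors.
The entropy of $g_i$ is the sum of $\log|\mu|$ over its eigenvalues $\mu$ of modulus greater than one~\cite{bowen}.
Therefore
\[
i\log\kappa\le h(\phi)<\infty.
\]
So $K_i$ is trivial for some $i$, and Step 2 applies with $\Delta=\Gamma$.

\emph{Step 4: the conjugacy.}
Proposition~\ref{prop:factor}(1) identifies $(Y,\Gamma^m,F)$ with the shadowing triple of $g_i$.
In particular $A$ is homeomorphic to a Euclidean space.
No nontrivial finite group acts freely on such a space, so $\Gamma$ is torsion-free.
By the facts recalled in Section~\ref{sec:examples}, $\Gamma_0$ is the group of an infra-nilmanifold, and $\alpha$ is conjugation by an affine map inducing an endomorphism $g$.
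This endomorphism has the same eigenvalues as $g_i$, so it is hyperbolic.
Its shadowing triple has group $\bigcup_n\alpha^{-n}(\Gamma_0)=\Gamma$ and automorphism $\alpha$.
By Proposition~\ref{prop:factor}(1) it is isomorphic to $(Y,\Gamma,F)$, and the conjugacy follows on passing to quotients.
\end{proof}

\begin{corollary}\label{cor:smooth}
A hyperbolic attractor with a shadowing cover is homeomorphic to an infra-nilmanifold or to a Cantor set bundle over one.
An Anosov diffeomorphism of a closed connected manifold is topologically conjugate to a hyperbolic affine diffeomorphism of an infra-nilmanifold if and only if its universal cover is a shadowing cover.
\end{corollary}

\begin{proof}
For a suitable metric these systems are Smale spaces, and their unstable sets are Euclidean spaces.
So Theorem~\ref{thm:main} applies.
The space $\varprojlim(M,g)$ is $M$ if $g$ has degree one, and a Cantor set bundle over $M$ otherwise.
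Only the first case is locally connected, which proves one direction for Anosov diffeomorphisms.
Conversely, when $g$ is invertible, the cover in Proposition~\ref{prop:model} is the universal cover $N$.
\end{proof}

\section{Homology}\label{sec:homology}

Let $(X,\phi)$ have connected unstable sets and a shadowing cover, and let $g\colon M\to M$ be given by Theorem~\ref{thm:main}.
We keep the notation of Section~\ref{sec:examples}, and put $u=\dim\fn^u$.
In the proof of Proposition~\ref{prop:model} we saw that $\beta$ normalizes $P$.
So a power of $\beta$ commutes with $P$, and $P$ preserves $\fn^u$.
Thus $\fn^u$ defines the unstable subbundle of $TM$.
Let $\mathcal O$ be its orientation local system, with fiber $\Z$.
The differential of $g$ identifies $g^*\mathcal O$ with $\mathcal O$.

\begin{theorem}\label{thm:homology}
For every $k\in\Z$ we have
\[
H^s_k(X,\phi)\cong\varinjlim\bigl(H^{u-k}(M,\mathcal O),g^*\bigr),\qquad
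H^s_k(X,\phi)\otimes\R\cong\bigl(H^{u-k}(\fn)\otimes\textstyle\bigwedge^u\fn^u\bigr)^P.
\]
\end{theorem}

\begin{proof}
The map $g$ preserves the normalized Haar measure, so $X$ has an invariant probability measure of full support and is non-wandering.
Its unstable sets are homeomorphic to $\R^u$.
For such a Smale space, \cite[Theorem~3.7]{py} identifies $H^s_k(X,\phi)$ with the cohomology of $X$ in degree $u-k$, with coefficients in the orientation system of the unstable sets.
That system is the pullback of $\mathcal O$.
The first formula now follows from the continuity of \v Cech cohomology under inverse limits.

As $g$ is a finite covering, the transfer shows that $g^*$ is injective on $H^\bullet(M,\mathcal O\otimes\R)$, hence bijective.
This space is the $P$-invariant part of the real cohomology of the nilmanifold $(\Delta_0\cap N)\backslash N$, twisted by the sign representation $\bigwedge^u\fn^u$.
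By Nomizu's theorem~\cite{nomizu}, left-invariant forms identify the cohomology of the nilmanifold with $H^\bullet(\fn)$.
This gives the second formula.
\end{proof}

\end{document}
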